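\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{property}[thm]{Property}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{introA}{Theorem \ref{thm:regularity}}
\newtheorem*{introB}{Theorem \ref{thm:bounded}}
\newtheorem*{introC}{Theorem \ref{thm:bott}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathfrak D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Mod}{Mod}

\title{Ball Decompositions and Bounded Bott Vanishing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
From the decompositions of a closed surface $\Sigma$ into discs we build a complex which computes the bounded cohomology of the discrete group $\Diff^r(\Sigma)$, for $0\le r\le\infty$. The complex does not depend on $r$, so the homeomorphism and diffeomorphism groups of $\Sigma$ have the same bounded cohomology in all degrees. We also prove that the even Miller--Morita--Mumford classes are bounded, which answers a question of Morita. It follows that Bott vanishing fails in bounded cohomology, which answers a question of Bowden: for $i\ge3$ and large genus, the class $\kappa_i$ dies in the cohomology of the diffeomorphism group but survives in its bounded cohomology.
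\end{abstract}

\tableofcontents

\section{Introduction}

We give a model for the bounded cohomology of the diffeomorphism group of a closed surface, in terms of decompositions of the surface into discs. We use it to study the Miller--Morita--Mumford (MMM) classes $\kappa_i$ of flat surface bundles. There are three main results.
\begin{itemize}
\item For every closed surface $\Sigma$ and every $r$, restriction
$H_b^*(\Homeo(\Sigma))\to H_b^*(\Diff^r(\Sigma))$ is an isomorphism. (See Theorem \ref{thm:regularity}.)
\item All the MMM classes of the mapping class group are bounded. This was known for the odd classes. (See Theorem \ref{thm:bounded}.)
\item For $i\geq 3$ and $g\ge 3i+1$, no bounded representative of $\kappa_i$ vanishes on the diffeomorphism group of the genus $g$ surface, although $\kappa_i$ itself does. (See Theorem \ref{thm:bott}.)
\end{itemize}

The model is suggested by the blob complex of Morrison and Walker \cite{MW}. They compute a global invariant of a manifold as a homotopy colimit over all of its decompositions into balls, so that one only has to understand the invariant on balls. Two decompositions need not have a common refinement. They get around this with a \emph{V-cone}: finitely many decompositions are each compared with one further decomposition in general position \cite[\S\S 6.1, 6.3, 7.1]{MW}. A V-cone consists of two homotopies, however many decompositions are involved and however complicated they are. It therefore has bounded norm, and this is what makes it useful in bounded cohomology.

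\medskip
\noindent{\bf Conventions.} Groups are discrete and cohomology has real coefficients. Throughout, $\Sigma$ is a closed connected smooth surface, not necessarily orientable, and $r\in\{0,1,\dots,\infty\}$, with $\Diff^0=\Homeo$. For a subgroup $\Gamma\subset\pi_0\Homeo(\Sigma)$ we write $G^r_\Gamma$ for its preimage in $\Diff^r(\Sigma)$. For the oriented surface $\Sigma_g$ of genus $g$, the orientation-preserving groups are written $\Diff^r_+(\Sigma_g)$ and $\Mod_g$.

\subsection{Structure of the paper}

The rest of the introduction describes the problems (\S\ref{ss:motivation}), lists the properties of the complex (\S\ref{ss:properties}), and states the results (\S\ref{ss:applications}). We construct the complex and establish its properties in \S\ref{sec:complex}, and deduce independence of regularity in \S\ref{sec:regularity}. In \S\ref{sec:mmm} we prove that the MMM classes are bounded. That section uses branched covers rather than decompositions, and can be read by itself. The two threads meet in \S\ref{sec:bott}. An appendix contains the homological algebra.

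\subsection{Motivation}\label{ss:motivation}

The bounded cohomology $H_b^*(G)$ of a group is the cohomology of $\ell^\infty(G^{*+1})^G$, and it carries a seminorm induced by the supremum norm. A class in $H^*(G)$ is \emph{bounded} if it lies in the image of $H_b^*(G)$.

The ordinary cohomology of a diffeomorphism group is sensitive to regularity. For a bundle $\pi\colon C\to B$ with fibre $\Sigma_g$, $g\ge2$, let $e$ be the Euler class of the vertical tangent bundle. The classes $\kappa_i=\pi_!(e^{i+1})$ define elements of $H^{2i}(\Mod_g)$, which are nonzero for large $g$. They remain nonzero on $\Homeo_+(\Sigma_g)$, by a theorem of Thurston. But Morita deduced from Bott's vanishing theorem that they are zero on $\Diff^r_+(\Sigma_g)$ when $i\ge3$ and $r\ge2$ \cite{Mor87}. This is the original obstruction to realizing $\Mod_g$ by diffeomorphisms. Bowden has asked whether the same vanishing holds in bounded cohomology \cite[\S3.2]{NY}.

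Behind this question there is an older one, since one needs the $\kappa_i$ to have bounded representatives in the first place. The odd classes come from the symplectic group, so they are bounded by a theorem of Gromov. Morita asked whether the even classes are bounded as well \cite{Mor88}; see also the problem collection \cite{Farb}. To our knowledge this has remained open.

The closest earlier work on regularity is that of Monod and Nariman \cite{MN}. They computed the bounded cohomology of the diffeomorphism groups of the circle and the disc, and found the same answer in each regularity, even though the ordinary cohomology differs. Fournier-Facio, Monod and Nariman treated the annulus and Euclidean spaces \cite{FMN}, and Zhou treated the diffeomorphism groups of $S^n$, $n\ge4$ \cite{Zhou}. These results all proceed by finding the answer. That route is not currently available for closed surfaces of positive genus, where Bowden, Hensel and Webb showed that $H_b^2(\Diff_0(\Sigma_g))$ is already infinite dimensional \cite{BHW}. Their paper also proves that homogeneous quasimorphisms are $C^0$-continuous, which is a degree two precursor of Theorem \ref{thm:regularity}. For measure-preserving groups, which we do not consider, see \cite{Br}.

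We take from \cite{MN} both the use of fat points and the method of boundedly acyclic resolutions. A different link between blob complexes and diffeomorphism groups, through Thurston's fragmentation, appears in \cite{Nar}.

\subsection{Formal properties}\label{ss:properties}

We will define a poset $\D^r$ of $C^r$ decompositions of $\Sigma$. Let $X^r$ be its nerve, so that $X^r_p$ is the set of chains $K_0\le\dots\le K_p$.

\begin{property}[Functoriality]\label{p:functor}
The group $\Diff^r(\Sigma)$ acts on $\D^r$. For $s\ge r$ there is a $\Diff^s(\Sigma)$-equivariant inclusion $\D^s\subset\D^r$.
\end{property}

\begin{property}[Contractibility]\label{p:contract}
The complex $0\to\R\to\ell^\infty(X^r_0)\to\ell^\infty(X^r_1)\to\cdots$ is exact. For $p\ge1$, a $p$-cocycle $f$ has a primitive of norm at most $(2p+1)\|f\|$.
\end{property}

Call a group \emph{boundedly acyclic} if its bounded cohomology vanishes in positive degrees. Call a family of groups \emph{uniformly boundedly acyclic} if for each $q\ge1$ there is a constant $C_q$ such that every bounded $q$-cocycle $f$, on any group of the family, has a primitive of norm at most $C_q\|f\|$.

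\begin{property}[Stabilizers]\label{p:stab}
The stabilizers in $G^r_\Gamma$ of the simplices of $X^r$ are uniformly boundedly acyclic.
\end{property}

\begin{property}[Orbits]\label{p:orbits}
The map $X^\infty/G^\infty_\Gamma\to X^r/G^r_\Gamma$ is an isomorphism of simplicial sets.
\end{property}

We write $Y_\Gamma$ for this common quotient, and $H_b^*(Y_\Gamma)$ for the cohomology of the complex of bounded functions on its simplices.

\subsection{Applications}\label{ss:applications}

\begin{introA}[Independence of regularity]
For all $\Gamma$ and $r$ we have $H_b^*(G^r_\Gamma)\cong H_b^*(Y_\Gamma)$. Restriction $H_b^*(G^0_\Gamma)\to H_b^*(G^r_\Gamma)$ is an isomorphism, and in each degree its inverse is bounded.
\end{introA}

This includes the full groups and their identity components.

\begin{introB}[Boundedness of the MMM classes]
For all $g\ge2$ and $i\ge1$, the class $\kappa_i\in H^{2i}(\Mod_g)$ is bounded.
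\end{introB}

\begin{introC}[Failure of bounded Bott vanishing]
Let $g\ge2$, and let $u\in H_b^*(\Mod_g)$ have nonzero image in $H^*(\Mod_g)$. Then for every $r$ the pullback of $u$ to $\Diff^r_+(\Sigma_g)$ has positive seminorm, and so is nonzero. This applies to every bounded representative of $\kappa_i$ when $g\ge3i+1$.
\end{introC}

\section{The complex of decompositions}\label{sec:complex}

\subsection{Definitions}

A first attempt would be to call a decomposition a graph in $\Sigma$ whose complement is a union of discs. For diffeomorphisms this goes wrong at the vertices, in two ways. The tangent directions at a vertex have smooth invariants which a homeomorphism can change. Also, the stabilizer of the graph involves a group of germs at a fixed point, to which no displacement argument applies. Both difficulties disappear if each vertex comes with a chart.

A $C^r$ \emph{fat point} is the germ at $0$ of a $C^r$ embedding $\R^2\to\Sigma$. Its \emph{centre} is the image of $0$. We regard it as a chart near its centre.

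\begin{defn}
A $C^r$ \emph{decomposition} $K$ of $\Sigma$ consists of a finite set of $C^r$ fat points with distinct centres, called \emph{vertices}, and a nonempty finite set of $C^r$ embedded compact unparametrized arcs, called \emph{edges}, such that:
\begin{enumerate}
\item the endpoints of each edge are vertices, and the interior of an edge contains no vertex and meets no other edge;
\item in the chart at a vertex, each edge ending there agrees near $0$ with a ray from $0$;
\item the union $|K|$ of the vertices and edges is connected, and each component of $\Sigma\setminus|K|$, called a \emph{face}, is an open disc.
\end{enumerate}
\end{defn}

\begin{defn}
We write $K\le L$, and say that $L$ \emph{refines} $K$, if:
\begin{enumerate}
\item $|K|\subset|L|$, and each fat point of $K$ is a fat point of $L$;
\item whenever a vertex of $L$ lies in the interior of an edge of $K$, that edge is a straight line in the chart at the vertex.
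\end{enumerate}
\end{defn}

This relation is transitive. Indeed, suppose that $J\le K\le L$ and that a vertex of $L$ is interior to an edge of $J$. Either it is a vertex of $K$, with the same chart, or it is interior to an edge of $K$, and in both cases the edge is straight there. So we obtain a poset $\D^r$. (Our order is opposite to the one in \cite{MW}.) Property \ref{p:functor} is clear.

The straightness condition has a consequence that we will need: \emph{if $K\le L$ in $\D^r$ and $L$ is smooth, then $K$ is smooth.} This holds because each edge of $K$ is a union of edges of $L$ which meet in straight lines in smooth charts.

We will use without comment the Schoenflies theorem and the existence of regular neighbourhoods for graphs in surfaces, in both the topological and the differentiable categories. For the topological statements see \cite{Moise}.

\subsection{Contractibility}

We begin with general position. When $r=0$ this takes a little care, because the given arcs may meet each other wildly.

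\begin{lem}\label{lem:genpos}
Fix a Riemannian metric on $\Sigma$. Let $E$ be a finite set of $C^r$ arcs in $\Sigma$ and let $\epsilon>0$. There is $Q\in\D^r$, with faces of diameter less than $\epsilon$, such that for each $\alpha\in E$:
\begin{enumerate}
\item $\alpha$ contains no vertex of $Q$, and $|Q|$ contains no endpoint of $\alpha$;
\item $\alpha\cap|Q|$ is finite, and each of its points is the centre of a $C^r$ fat point in which $\alpha$ and $|Q|$ are the two coordinate axes.
\end{enumerate}
\end{lem}

\begin{proof}
Start with a fine geodesic triangulation $Q$, with normal coordinates as the charts at its vertices. If $r\ge1$, move $Q$ by a generic small diffeomorphism and apply the transversality theorem. At a transverse intersection, $C^r$ defining functions for the two curves give the required chart.

Now let $r=0$, and let $F$ be the union of the arcs in $E$. Let $A$ consist of their endpoints together with, for each ordered pair $\alpha,\beta\in E$, the frontier of $\alpha\cap\beta$ in $\alpha$. Each of these frontiers is a closed nowhere dense subset of an arc. Thus $A$ is a finite union of compact zero-dimensional sets, and so it is compact and zero-dimensional. If $x\in F\setminus A$, then all the arcs through $x$ have the same germ at $x$. Hence $F\setminus A$ is a closed one-dimensional submanifold of $\Sigma\setminus A$, and near each of its points every arc of $E$ either coincides with it or is absent.

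The set $A$ lies in the interiors of finitely many disjoint closed discs of arbitrarily small diameter \cite[\S13]{Moise}. A homeomorphism supported in these discs compresses $A$ into the complement of $|Q|$. After applying its inverse to $Q$, we have $|Q|\subset\Sigma\setminus A$. Triangulate $\Sigma\setminus A$ so that $F\setminus A$ is a subcomplex. Graphs in surfaces are tame \cite[\S10]{Moise}, so a further small homeomorphism, compactly supported in $\Sigma\setminus A$, makes $|Q|$ piecewise linear and puts it in general position with respect to this subcomplex. The resulting $Q$ has the stated properties.
\end{proof}

The next lemma is our version of the V-cone lemma of \cite[\S6.1]{MW}.

\begin{lem}[V-cones]\label{lem:vcone}
Let $\cP\subset\D^r$ be finite. There are $Q\in\D^r$ and an order-preserving map $c\colon\cP\to\D^r$ such that $K\le c(K)$ and $Q\le c(K)$ for all $K\in\cP$.
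\end{lem}

\begin{proof}
Apply Lemma \ref{lem:genpos} to the set $E$ of all edges of all members of $\cP$, with $\epsilon$ smaller than the diameter of every $|K|$, $K\in\cP$. No $|K|$ fits inside a face of $Q$, so each $|K|$ meets $|Q|$. For each point $x\in|Q|$, and each germ $\alpha$ at $x$ of a member of $E$ through $x$, choose a fat point $\varphi_{x,\alpha}$ as in part 2 of that lemma. It matters that this choice depends only on the germ $\alpha$.

Define $c(K)$ to have graph $|K|\cup|Q|$. Its fat points are those of $K$, those of $Q$, and the $\varphi_{x,\alpha}$ for $x\in|K|\cap|Q|$, where $\alpha$ is the germ of $|K|$ at $x$. Its edges are the edges of $K$ and $Q$, cut at the new vertices. The graph is connected, so it can be built from $|K|$ by successively adding edges with at least one endpoint on the graph already built. Each addition either slits a face or cuts it into two discs. Hence $c(K)$ is a decomposition, and it refines both $K$ and $Q$.

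Suppose that $K\le L$ in $\cP$. A point $x\in|K|\cap|Q|$ is not a vertex of $L$, so $|K|$ and $|L|$ have the same germ at $x$. Thus every fat point of $c(K)$ is one of $c(L)$. Finally, let $v$ be a vertex of $c(L)$ which is interior to an edge of $c(K)$. If $v$ is a vertex of $L$, then this edge lies in $|K|$, and it is straight at $v$ because $K\le L$. Otherwise $v$ is a point of $|L|\cap|Q|$ outside $|K|$, and the edge lies in $|Q|$, which is a coordinate axis at $v$. So $c(K)\le c(L)$.
\end{proof}

\begin{proof}[Proof of Property \ref{p:contract}]
By Lemma \ref{lem:vcone} the poset $\D^r$ is nonempty and connected, which gives exactness through degree zero.

Let $f$ be a bounded $p$-cocycle, $p\ge1$, and let $\cP\subset\D^r$ be finite. Two order-preserving maps $a\le b$ from $\cP$ to $\D^r$ are chain homotopic by the prism operator
\[
(K_0,\dots,K_{p-1})\longmapsto\sum_{j=0}^{p-1}(-1)^j\,(aK_0,\dots,aK_j,bK_j,\dots,bK_{p-1}),
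\]
which has $p$ terms. Lemma \ref{lem:vcone} joins the inclusion of $\cP$ to the constant map $Q$ by two such homotopies. The pullback of $f$ along the constant map is a constant cocycle, and it has a constant primitive of norm at most $\|f\|$. Hence there is a function $u$ on $X^r_{p-1}$, with $\|u\|\le(2p+1)\|f\|$, such that $\delta u=f$ on all chains in $\cP$.

The functions with these two properties form a nonempty compact set in the topology of pointwise convergence, and this set shrinks as $\cP$ grows. A function in the intersection of all these sets is the required primitive.
\end{proof}

\subsection{Stabilizers}

For $K\in\D^r$, let $S_K$ be the group of $C^r$ diffeomorphisms which preserve $|K|$ and are the identity near every vertex. An edge is determined by its germ at an endpoint, so an element of $S_K$ preserves every edge, and therefore fixes every $J\le K$. It is also isotopic to the identity: first straighten it along the edges, and then use the Alexander trick in the faces. Let $N_K\subset S_K$ be the subgroup of elements which are the identity near all of $|K|$.

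A group $G$ has \emph{commuting conjugates} if for each finitely generated $H\subset G$ there is $t\in G$ with $[H,t^kHt^{-k}]=1$ for all $k\ge1$. We use three known facts.
\begin{itemize}
\item Groups with commuting conjugates are boundedly acyclic \cite[Theorem 1.3]{CFLM}.
\item Amenable groups are boundedly acyclic \cite{Gro}.
\item If $N$ is a boundedly acyclic normal subgroup of $G$, then $H_b^*(G/N)\cong H_b^*(G)$ \cite{MN,MR}.
\end{itemize}

\begin{lem}\label{lem:conj}
Both $N_K$ and $S_K/N_K$ have commuting conjugates.
\end{lem}

\begin{proof}
Each face is diffeomorphic to $\R^2$, and a finitely generated subgroup of $N_K$ is supported in a union of compact discs, one in each face. Choose $t\in N_K$ whose positive powers all move these discs off themselves. This proves the first claim.

Let $H\subset S_K$ be finitely generated, so that $H$ acts trivially on some open neighbourhood $U$ of the vertices. Choose a compact subarc in the interior of each edge so that the union $I$ of these subarcs contains $|K|\setminus U$. Working in disjoint rectangles about slightly longer subarcs, choose $t\in S_K$ which slides each edge along itself in one direction and moves its subarc off itself. Then $t^kI\cap I=\emptyset$ for all $k\ge1$.

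Take $h\in H$ and $h'\in t^kHt^{-k}$. The element $h$ preserves $I$ and is the identity near $|K|\setminus I$. Likewise $h'$ preserves $t^kI$ and is the identity near $|K|\setminus t^kI$. So $hh'$ and $h'h$ both agree with $h$ near $I$, with $h'$ near $t^kI$, and with the identity near the rest of $|K|$. Hence $[h,h']\in N_K$.
\end{proof}

\begin{proof}[Proof of Property \ref{p:stab}]
Let $\sigma$ be a simplex of $X^r$, with last element $K(\sigma)$ and stabilizer $T_\sigma\subset G^r_\Gamma$. The group $T_\sigma$ permutes the finitely many fat points of $K(\sigma)$. By the remarks at the start of this subsection, the kernel of this action is $S_{K(\sigma)}$. Taking restricted direct products over all $\sigma$, we get a normal series
\[
\bigoplus_\sigma N_{K(\sigma)}\ \subset\ \bigoplus_\sigma S_{K(\sigma)}\ \subset\ T:=\bigoplus_\sigma T_\sigma .
\]
Having commuting conjugates passes to restricted products, so by Lemma \ref{lem:conj} the first group and the first quotient are boundedly acyclic. The last quotient is locally finite, hence amenable. So $T$ is boundedly acyclic.

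By the open mapping theorem, there is a constant $C_q$ such that each bounded $q$-cocycle $f$ on $T$ has a primitive of norm at most $C_q\|f\|$. Each $T_\sigma$ is a retract of $T$. We can therefore pull a cocycle on $T_\sigma$ back to $T$, choose a primitive there, and restrict it. Thus the same $C_q$ works for every $T_\sigma$.
\end{proof}

\subsection{Orbits}

In the next two lemmas, an equation such as $hK=L$, for a homeomorphism $h$, is an equation in $\D^0$.

\begin{lem}\label{lem:straighten}
Let $K,L\in\D^r$, and let $h$ be a homeomorphism with $hK=L$. There is $h'\in\Diff^r(\Sigma)$, isotopic to $h$, such that $h'J=hJ$ for all $J\le K$.
\end{lem}

\begin{proof}
We may assume $r\ge1$. If $\varphi$ is a fat point of $K$, then $h\varphi$ is a fat point of $L$. So $h=(h\varphi)\varphi^{-1}$ is already a $C^r$ embedding near each vertex. Put $h'=h$ on small round discs in the vertex charts.

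Join these discs by thin bands along the edges, to form a regular neighbourhood $N$ of $|K|$. Extend $h'$ over the bands to a $C^r$ embedding of $N$, onto a regular neighbourhood of $|L|$, with $h'(\alpha)=h(\alpha)$ for every edge $\alpha$. The only possible obstruction is that the two ends of a band disagree about which side of $\alpha$ goes to which side of $h(\alpha)$. The existence of $h$ rules this out.

The closed complements of $N$ and $h'(N)$ are unions of discs, one for each face, and $h'$ matches their boundary circles. An embedding of a collar of the boundary of a $2$-disc extends over the disc, after shrinking the collar. So $h'$ extends to a $C^r$ diffeomorphism of $\Sigma$. The homeomorphism $h^{-1}h'$ preserves $|K|$ and is the identity near the vertices. As we saw in the previous subsection, it is then isotopic to the identity and fixes every $J\le K$.
\end{proof}

\begin{lem}\label{lem:smoothing}
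For each $K\in\D^0$ there are $L\in\D^\infty$ and a homeomorphism $h$, isotopic to the identity, with $hL=K$.
\end{lem}

\begin{proof}
Cut $\Sigma$ into round discs in the vertex charts, bands along the edges, and one disc in each face. Glue smooth models of these pieces in the same pattern, keeping the charts and the directions of the rays. This gives a smooth surface $\Sigma'$, a smooth decomposition $L'$ of it, and a homeomorphism $a\colon\Sigma'\to\Sigma$ with $aL'=K$. Any homeomorphism of smooth surfaces is isotopic to a diffeomorphism \cite{Hat}. Let $b$ be a diffeomorphism isotopic to $a$, and put $L=bL'$ and $h=ab^{-1}$.
\end{proof}

\begin{proof}[Proof of Property \ref{p:orbits}]
Let $K_0\le\dots\le K_p$ be a chain in $\D^r$. By Lemmas \ref{lem:smoothing} and \ref{lem:straighten}, there is $h\in\Diff^r(\Sigma)$, isotopic to the identity, such that $h^{-1}K_p$ is smooth. Then all the $h^{-1}K_j$ are smooth. This proves surjectivity.

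Suppose that $h\in G^r_\Gamma$ carries one smooth chain to another. Apply Lemma \ref{lem:straighten}, in the smooth case, to the last elements of the two chains. It gives a smooth diffeomorphism with the same mapping class as $h$ and the same effect on the chain. This proves injectivity.
\end{proof}

\section{Independence of regularity}\label{sec:regularity}

\begin{thm}\label{thm:regularity}
For all $\Gamma$ and $r$ we have $H_b^*(G^r_\Gamma)\cong H_b^*(Y_\Gamma)$. Restriction
\[
\rho\colon H_b^*(G^0_\Gamma)\longrightarrow H_b^*(G^r_\Gamma)
\]
is an isomorphism, and in each degree there is a constant $C$ with $\|u\|\le C\|\rho u\|$ for all $u$.
\end{thm}

\begin{proof}
By Properties \ref{p:contract} and \ref{p:stab}, Lemma \ref{lem:resolution} applies to the action of $G^r_\Gamma$ on $X^r$. Its naturality gives a commutative square
\[
\begin{array}{ccc}
H_b^*(X^r/G^r_\Gamma)&\xrightarrow{\ \cong\ }&H_b^*(G^r_\Gamma)\\[2pt]
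\big\downarrow&&\big\downarrow\\[2pt]
H_b^*(X^\infty/G^\infty_\Gamma)&\xrightarrow{\ \cong\ }&H_b^*(G^\infty_\Gamma).
\end{array}
\]
The left arrow is an isomorphism by Property \ref{p:orbits}, so the right arrow is one too. This holds for every $r$, including $r=0$, and therefore $\rho$ is an isomorphism.

For the estimate, let $C_b^q$ and $Z_b^q$ denote bounded cochains and cocycles. The map
\[
Z_b^q(G^0_\Gamma)\oplus C_b^{q-1}(G^r_\Gamma)\to Z_b^q(G^r_\Gamma),\qquad (z,w)\mapsto\rho z+\delta w,
\]
is a bounded surjection of Banach spaces. By the open mapping theorem, any cocycle $f$ representing $\rho u$ can be written as $\rho z+\delta w$ with $\|z\|\le C\|f\|$. Since $\rho$ is injective on cohomology, $z$ represents $u$.
\end{proof}

\section{Boundedness of the MMM classes}\label{sec:mmm}

\subsection{Outline}

\begin{thm}\label{thm:bounded}
For all $g\ge2$ and $i\ge1$, the class $\kappa_i\in H^{2i}(\Mod_g)$ is bounded.
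\end{thm}

The odd classes are detected by the intersection form on $H^1(\Sigma_g)$. We will detect the even classes by the intersection form of a $4$-manifold, namely a cover of $\Sigma_g\times\Sigma_g$ branched along the diagonal. Such covers go back to Kodaira, Atiyah and Hirzebruch \cite{Kod,At,Hir}, and Morita iterated their construction to show that the MMM classes are nonzero \cite{Mor87}. Our step is to let the $4$-manifold vary over the moduli space of curves, and to use its middle cohomology as a flat bundle.

We need two published results. In the second, $L$ is the total Hirzebruch class.
\begin{itemize}
\item \emph{Gromov's theorem} \cite{Gro,Buc}. If $G\subset GL_N(\R)$ is a real algebraic subgroup, then every class in the image of $H^*(BG)\to H^*(BG^\delta)$ is bounded.
\item \emph{The family signature theorem} \cite{At,AS,RW}. Let $f\colon Z\to B$ be a smooth oriented bundle with closed $2d$-dimensional fibres and vertical tangent bundle $T_f$. The middle cohomology of the fibres is a flat bundle with structure group $G=O(p,q)$ if $d$ is even, and $G=Sp_{2N}(\R)$ if $d$ is odd. Each homogeneous component of $f_!L(T_f)$ is pulled back from $BG$ along the classifying map of this bundle.
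\end{itemize}

Let $B$ be the moduli space of genus $g$ curves with level $3$ structure, and let $\pi\colon C\to B$ be the universal curve. Then $B$ is a smooth quasi-projective variety, and it is a classifying space for a subgroup of finite index in $\Mod_g$. By transfer, it is enough to show that $\kappa_i$ is bounded on that subgroup. The bounded classes form a subalgebra of $H^*(B)$. By the two results above, this subalgebra contains the components of $f_!L(T_f)$ for every bundle $f$ over $B$ of the kind described.

Write
\[
\ell(x)=\frac{x}{\tanh x}=\sum_{k\ge0}b_kx^{2k}.
\]
Here $b_0=1$, and each $b_k=2^{2k}B_{2k}/(2k)!$ is nonzero, because the even Bernoulli numbers are nonzero. The class $L$ of a complex bundle is the product of the values of $\ell$ on its Chern roots. Taking $f=\pi$ gives
\[
\pi_!\ell(e)=\sum_{k\ge1}b_k\,\kappa_{2k-1},
\]
which recovers the boundedness of the odd classes. For the even classes we use the following lemma.

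\begin{lem}\label{lem:branched}
For arbitrarily large integers $m$, there are a smooth bundle $f\colon Z\to B$ of closed oriented $4$-manifolds and an integer $D>0$ such that
\begin{equation}\label{eq:main}
\frac1D\,f_!L(T_f)=\bigl(\pi_!\ell(e)\bigr)^2+\pi_!\left(\ell(e)\,\frac{\ell(e/m)-\ell(e)}{e}\right).
\end{equation}
The fraction on the right denotes the power series $(\ell(x/m)-\ell(x))/x$ evaluated at $e$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:bounded}]
Fix $j\ge1$ and take the part of \eqref{eq:main} in degree $4j$. The left side is bounded. So is the first term on the right, which is a polynomial in the odd classes. The second term is $a_j(m^{-2})\,\kappa_{2j}$, where
\[
a_j(t)=\sum_{k=1}^{j+1}b_k\,b_{j+1-k}\,(t^k-1).
\]
This polynomial has degree $j+1$ and leading coefficient $b_{j+1}\ne0$. Hence $a_j(m^{-2})\ne0$ for all large $m$, and $\kappa_{2j}$ is bounded.
\end{proof}

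For example, $a_1(t)=(t-1)(4-t)/45$. In degree zero, \eqref{eq:main} says that the fibre has signature $D(2g-2)(1-m^{-2})/3$, in agreement with Hirzebruch's formula for branched covers.

\subsection{Technical details}

\begin{proof}[Proof of Lemma \ref{lem:branched}]
Let $W=C\times_BC$, with projection $q\colon W\to B$ and diagonal $\Delta\subset W$.

We first construct $Z$. The group $\pi_1(W\setminus\Delta)$ is a subgroup of finite index in the pure mapping class group of $\Sigma_g$ with two marked points $x,y$. That mapping class group embeds in the automorphism group of the free group $\pi_1(\Sigma_g\setminus\{x\},y)$, so it is residually finite \cite{Bau}. A meridian $\mu$ of $\Delta$ corresponds to the Dehn twist about a curve enclosing $x$ and $y$, and has infinite order. So there are finite quotients of $\pi_1(W\setminus\Delta)$ in which the order $m$ of $\mu$ is as large as we like. Choose one, and let $D$ be its cardinality.

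By the Riemann existence theorem, the corresponding Galois cover of $W\setminus\Delta$ extends to a finite morphism $p\colon Z\to W$ of degree $D$, with $Z$ normal. Let $R$ be the reduced preimage of $\Delta$. The divisor $\Delta$ is smooth and connected, and it submerses onto $B$. So near each of its points we can choose analytic coordinates $(z,w,b)$ on $W$ in which $\Delta=\{z=0\}$ and $q$ is the projection to $b$. Over this neighbourhood, each sheet of $p$ has the form
\[
(z,w,b)\longmapsto(z^m,w,b).
\]
It follows that $Z$ and $R$ are smooth, that $p^*\Delta=mR$, and that $f=q\circ p$ is a proper submersion. So $f$ is a smooth bundle of compact complex surfaces. We do not need its fibres to be connected.

Next we compute $T_f$. Let $T_f(-\log R)$ be the sheaf of vertical vector fields tangent to $R$, which is locally free with basis $z\partial_z,\partial_w$. Define $T_q(-\log\Delta)$ in the same way. The local form of $p$ shows that its derivative is an isomorphism
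\[
T_f(-\log R)\cong p^*T_q(-\log\Delta).
\]
The quotient of $T_f$ by $T_f(-\log R)$ is the normal bundle $\cO_R(R)$, which is also the quotient of $\cO(R)$ by $\cO$. So in the Grothendieck groups of $Z$ and $W$ we have
\begin{align*}
[T_f]&=[T_f(-\log R)]+[\cO(R)]-1,\\
[T_q]&=[T_q(-\log\Delta)]+[\cO(\Delta)]-1.
\end{align*}
Therefore $[T_f]=p^*[T_q]+[\cO(R)]-[\cO(mR)]$.

Let $d\in H^2(W)$ be the class dual to $\Delta$, so that $c_1(\cO(R))=p^*d/m$. Let $e_1$ and $e_2$ be the pullbacks of $e$ along the two projections $W\to C$. Since $L$ is multiplicative,
\[
L(T_f)=p^*\left(\ell(e_1)\,\ell(e_2)\,\frac{\ell(d/m)}{\ell(d)}\right).
\]
Write $\ell(x/m)/\ell(x)=1+x\,s(x)$ for a power series $s$. As $p_!p^*$ is multiplication by $D$, we obtain
\[
\frac1D\,f_!L(T_f)=q_!\bigl(\ell(e_1)\ell(e_2)\bigr)+q_!\bigl(d\cdot\ell(e_1)\ell(e_2)s(d)\bigr).
\]
The first term is $(\pi_!\ell(e))^2$. For the second, $q_!(d\cdot\alpha)=\pi_!(\alpha|_\Delta)$ for any class $\alpha$. The normal bundle of $\Delta\cong C$ is $T_\pi$, so $e_1$, $e_2$ and $d$ all restrict to $e$. The second term is thus $\pi_!(\ell(e)^2s(e))$. Since
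\[
\ell(x)^2s(x)=\ell(x)\,\frac{\ell(x/m)-\ell(x)}{x},
\]
this proves \eqref{eq:main}.
\end{proof}

In degrees at most $(2g-2)/3$, the ring $H^*(\Mod_g)$ agrees with the polynomial ring $\R[\kappa_1,\kappa_2,\dots]$. This is the Madsen--Weiss theorem \cite{MaW} combined with Harer stability, in the range given in \cite{Wahl}. Since bounded classes form a subalgebra, we obtain the following.

\begin{cor}\label{cor:stable}
The comparison map $H_b^k(\Mod_g)\to H^k(\Mod_g)$ is surjective for $k\le(2g-2)/3$. \qed
\end{cor}

\section{Bott vanishing in bounded cohomology}\label{sec:bott}

\begin{thm}\label{thm:bott}
Let $g\ge2$, and let $u\in H_b^*(\Mod_g)$ have nonzero image in $H^*(\Mod_g)$. Then for every $r$ the pullback of $u$ to $\Diff^r_+(\Sigma_g)$ has positive seminorm, and so is nonzero. This applies to every bounded representative of $\kappa_i$ when $g\ge3i+1$.
\end{thm}

\begin{proof}
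Thurston's theorem says that the map from the classifying space of the discrete group $\Homeo_+(\Sigma_g)$ to that of the topological group is a homology isomorphism \cite{Thu,McD}. The components of the topological group are weakly contractible \cite{Ham}. Hence
\[
H^*(\Mod_g)\longrightarrow H^*(\Homeo_+(\Sigma_g))
\]
is an isomorphism.

So the pullback $u_0$ of $u$ to $\Homeo_+(\Sigma_g)$ has nonzero value on some finite cycle $z$. This gives
\[
\|u_0\|\ge\frac{|\langle u_0,z\rangle|}{\|z\|_1}>0.
\]
The pullback of $u$ to $\Diff^r_+(\Sigma_g)$ is the restriction of $u_0$. It has positive seminorm by Theorem \ref{thm:regularity}, applied with $\Gamma=\Mod_g$.

For the last statement, bounded representatives of $\kappa_i$ exist by Theorem \ref{thm:bounded}. If $g\ge3i+1$, then $2i\le(2g-2)/3$, and so $\kappa_i\neq0$.
\end{proof}

When $i\ge3$ and $r\ge2$, these classes have zero image in ordinary cohomology, by Morita's theorem. So a bounded cocycle for $\kappa_i$, pulled back from $\Mod_g$, has a primitive on the diffeomorphism group, but for $g\ge3i+1$ it has no bounded primitive. This is the negative answer to Bowden's question, and it does not depend on the choice of bounded representative. The same argument applies to every nonzero polynomial in the $\kappa_i$ in the range of Corollary \ref{cor:stable}.

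We have not decided whether $H_b^*(\Mod_g)\to H_b^*(\Diff^r_+(\Sigma_g))$ is injective on classes whose image in $H^*(\Mod_g)$ is zero. We also do not know whether the isomorphism of Theorem \ref{thm:regularity} is an isometry.

\appendix
\section{Boundedly acyclic resolutions}

The following lemma is a form of \cite[Theorem 3.3]{MN}. We include the proof because we rely on its naturality.

\begin{lem}\label{lem:resolution}
Let a group $G$ act on a simplicial set $X$. Suppose that
\begin{itemize}
\item the complex $0\to\R\to\ell^\infty(X_0)\to\ell^\infty(X_1)\to\cdots$ is exact; and
\item for each $p$, the stabilizers of the $p$-simplices are uniformly boundedly acyclic.
\end{itemize}
Then there is an isomorphism $H_b^*(X/G)\cong H_b^*(G)$, which is natural for maps between pairs $(G,X)$ satisfying these conditions.
\end{lem}

\begin{proof}
Consider the first quadrant double complex
\[
A^{p,q}=\ell^\infty(X_p\times G^{q+1})^G.
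\]
It receives natural augmentations from $\ell^\infty(G^{q+1})^G$ and from $\ell^\infty(X_p/G)$. It suffices to show that both augmented directions are exact.

Fix $q$. Since $G$ acts freely on $G^{q+1}$, the complex $A^{*,q}$ is the bounded product of copies of $\ell^\infty(X_*)$ indexed by $G^{q+1}/G$. By the open mapping theorem, primitives in $\ell^\infty(X_*)$ can be chosen with norm bounded by a fixed multiple of the norm of the cocycle. So $A^{*,q}$ is a resolution of $\ell^\infty(G^{q+1})^G$.

Now fix $p$. The complex $A^{p,*}$ is the bounded product, over representatives $\sigma$ of the orbits in $X_p$, of the complexes $\ell^\infty(G^{*+1})^{T_\sigma}$, where $T_\sigma$ is the stabilizer. Choose a $T_\sigma$-equivariant retraction of sets $G\to T_\sigma$. It makes this complex chain homotopy equivalent to $\ell^\infty(T_\sigma^{*+1})^{T_\sigma}$, by a prism operator whose norm depends only on the degree. So in positive degrees, cocycles have primitives with a bound independent of $\sigma$. In degree zero the cocycles are constant on each factor. Hence $A^{p,*}$ is a resolution of $\ell^\infty(X_p/G)$.
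\end{proof}

\end{document}
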